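\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\te}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\E}{\mathcal{E}}

\title{Global Existence and Large-Time Behavior of Solutions to the Compressible Navier--Stokes System in Unbounded Domains with Temperature-Dependent Viscosity and Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-dimensional Navier--Stokes system for an ideal polytropic gas on the line and the half-line, with viscosity and heat conductivity proportional to $\te^\alpha$ and $\te^\beta$. For all fixed exponents with $\beta\ge0$, $\alpha+\beta\le1$ and $0<3\alpha-\beta\le1$, arbitrarily large $H^1$ data generate a global strong solution. Its specific volume and temperature stay between positive constants for all time, and it converges to the far-field state. The range contains the hard-sphere gas, $\alpha=\beta=1/2$. Earlier large-data results of this kind required $\alpha$ to vanish or to be small in terms of the data.
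\end{abstract}

\section{Introduction}

In the Lagrangian mass coordinate $x\in\Om\subset\R$, a viscous and heat-conducting ideal polytropic gas obeys
\begin{align}
v_t&=u_x,\label{e1}\\
u_t+P_x&=\Big(\mu\frac{u_x}{v}\Big)_x,\label{e2}\\
\Big(c_v\te+\frac{u^2}{2}\Big)_t+(Pu)_x&=\Big(\ka\frac{\te_x}{v}+\mu\frac{uu_x}{v}\Big)_x.\label{e3}
\end{align}
Here $v>0$ is the specific volume, $u$ the velocity, $\te>0$ the temperature and $P=R\te/v$ the pressure, and $R,c_v$ are positive constants. The viscosity $\mu$ and the heat conductivity $\ka$ are smooth positive functions of $\te$. The main example is
\begin{equation}\label{pow}
\mu=\tilde\mu\te^\alpha,\qquad \ka=\tilde\ka\te^\beta,\qquad \tilde\mu,\tilde\ka>0,\quad \alpha,\beta\ge0.
\end{equation}
We prescribe
\begin{equation}\label{ic}
(v,u,\te)|_{t=0}=(v_0,u_0,\te_0),\qquad (v,u,\te)\to(1,0,1)\ \text{ as }|x|\to\infty,
\end{equation}
in one of three settings:
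\begin{align}
&\Om=\R;\label{b1}\\
&\Om=(0,\infty),\quad u(0,t)=0,\quad \te_x(0,t)=0;\label{b2}\\
&\Om=(0,\infty),\quad u(0,t)=0,\quad \te(0,t)=1.\label{b3}
\end{align}

Kinetic theory singles out the case $\alpha=\beta$. For an intermolecular potential $r^{-a}$, the Chapman--Enskog expansion gives $\alpha=\beta=\frac12+\frac2a$ (see \cite{cc}). Hard spheres have $\alpha=\beta=1/2$, and Maxwellian molecules have $\alpha=\beta=1$.

For constant coefficients, large global solutions were constructed by Kazhikhov--Shelukhin \cite{ks} on an interval and by Kazhikhov \cite{ka} on the line. In unbounded domains, Jiang \cite{ji} bounded $v$ uniformly in time, and Li--Liang \cite{ll} proved convergence to equilibrium. For $\alpha=0$ and $\beta>0$, bounded domains are treated in \cite{jk,pz,hs}. In unbounded domains, existence is due to Li--Shu--Xu \cite{lsx}, and the uniform bounds and convergence to Li--Xu \cite{lx}, who left the case $\alpha>0$ open.

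For $\alpha>0$, the global results known to us contain a parameter that must be small in terms of the data. In Liu--Yang--Zhao--Zou \cite{lyzz} it is $R/c_v$. In Wang--Zhao \cite{wz}, Sun--Zhang--Zhao \cite{szz} and Dong--Guo \cite{dg} it is $\alpha$. In Li--Lu--Shang \cite{lls}, where $\alpha>2$ and $\beta>2\alpha+4$, it is the inverse of the boundary temperature. The closest work is that of Wang--Zhang \cite{wzh}, who extend the theorem of \cite{lx} to $0\le\alpha\le\ve_0$, with $\ve_0$ depending on the size of the data. None of these results covers all data for a fixed gas with $\alpha>0$. Our aim is to do so.

We assume that
\begin{equation}\label{data}
v_0-1,\ u_0,\ \te_0-1\in H^1(\Om),\qquad \inf v_0>0,\qquad\inf\te_0>0,
\end{equation}
and that the data satisfy the Dirichlet conditions in \eqref{b2} or \eqref{b3} when these are imposed. A \emph{strong solution} on $[0,T]$ has $v$ and $\te$ bounded away from zero and satisfies
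\[
(v-1,u,\te-1)\in C([0,T];H^1(\Om)),\qquad u_t,\te_t,u_{xx},\te_{xx}\in L^2(\Om\times(0,T)).
\]
The local theory is standard (cf.\ \cite{akm} and \cite[Section 3]{wzh}). One freezes the coefficients and contracts in the $L^2$ energy norm, using that $\|(u_x,\te_x)\|_{L^2(0,T;L^\infty)}=O(T^{1/4})$. Only the smoothness and positivity of $\mu$ and $\ka$ are needed.

\begin{lemma}[Local existence]\label{loc}
Under \eqref{data}, each of the three problems has a unique strong solution on some interval $[0,T_0]$. The time $T_0$ is bounded below in terms of $R,c_v,\mu,\ka$, the $H^1$ norms in \eqref{data}, $\inf v_0$ and $\inf\te_0$.
\end{lemma}

Our main result is the following.

\begin{theorem}\label{th1}
Let $\mu,\ka$ be given by \eqref{pow} with
\begin{equation}\label{range}
\alpha+\beta\le1,\qquad 0<3\alpha-\beta\le1.
\end{equation}
Under \eqref{data}, the problem \eqref{e1}--\eqref{e3}, \eqref{ic}, with any of \eqref{b1}--\eqref{b3}, has a unique global strong solution. There is a constant $C_0$, depending only on $R,c_v$, the laws $\mu,\ka$, $\|(v_0-1,u_0,\te_0-1)\|_{H^1}$, $\inf v_0$ and $\inf\te_0$, such that
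\begin{gather}
C_0^{-1}\le v\le C_0,\qquad C_0^{-1}\le\te\le C_0\qquad\text{on }\overline\Om\times[0,\infty),\label{c1}\\
\sup_{t\ge0}\|(v-1,u,\te-1)\|_{H^1}+\int_0^\infty\big(\|v_x\|_{L^2}^2+\|(u_x,\te_x)\|_{H^1}^2\big)dt\le C_0.\label{c2}
\end{gather}
Moreover, for every $r\in(2,\infty]$,
\begin{equation}\label{c3}
\lim_{t\to\infty}\big(\|(v-1,u,\te-1)(t)\|_{L^r}+\|(v_x,u_x,\te_x)(t)\|_{L^2}\big)=0.
\end{equation}
\end{theorem}

In particular, this holds for $0<\alpha=\beta\le1/2$, and for $\beta=0$, $0<\alpha\le1/3$. The proof does not need exact powers.

\begin{theorem}\label{th2}
The conclusions of Theorem \ref{th1} hold whenever, for some constant $A$,
\begin{align}
&\te|\mu_\te|+\te^2|\mu_{\te\te}|\le A\mu,\qquad \te|\ka_\te|\le A\ka &&\text{for }\te>0,\label{H1}\\
&\mu+\ka\le A,\qquad \te(\mu+\ka)^2\le A\mu^3\ka&&\text{for }\te\le1,\label{H2}\\
&A^{-1}\le\mu\te^{-\alpha}\le A,\qquad A^{-1}\le\ka\te^{-\beta}\le A&&\text{for }\te\ge1,\label{H3}
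\end{align}
where
\begin{equation}\label{H4}
0\le\beta<3\alpha,\qquad\alpha+|\alpha-\beta|<1.
\end{equation}
\end{theorem}

For example, $\mu$ and $\ka$ may be multiples of $(\te_*+\te)^\alpha$, with any $\te_*>0$ and $0<\alpha<1$. For the remaining laws we obtain a criterion that involves only the temperature.

\begin{corollary}\label{cor}
Assume \eqref{data}, and let $[0,T^*)$ be the maximal interval of existence. Suppose that on $\Om\times[0,T^*)$ either
\begin{enumerate}
\item[(i)] $\inf\te>0$, and $\mu,\ka$ are power laws satisfying \eqref{H4}, for instance $0<\alpha=\beta<1$; or
\item[(ii)] $\inf\te>0$ and $\sup\te<\infty$, with $\mu,\ka$ arbitrary smooth positive functions.
\end{enumerate}
Then $T^*=\infty$ and \eqref{c1}--\eqref{c3} hold, with $C_0$ depending also on the assumed bounds.
\end{corollary}

\begin{remark}
We do not prove unconditional existence for $1/2<\alpha=\beta\le1$. When $\alpha=\beta$, the system is invariant under multiplying $(u,\te,x,t)$ by $(\lambda,\lambda^2,\lambda^{2\alpha-1},\lambda^{2\alpha-2})$, and the total entropy production is then multiplied by $\lambda^{2\alpha-1}$. Hard spheres are therefore the critical case for the entropy estimate as $\te\to0$. The restrictions \eqref{H4} arise at high temperature and are probably technical. For $\beta\ge3\alpha$, the results of \cite{ll,lx,wzh} are not contained in ours.
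\end{remark}

Let us describe the proof. With $\si=\mu u_x/v-P$, we have $u_t=\si_x$ and $(\ln v)_t=\si/\mu+P/\mu$. For constant $\mu$, the time integral of $\si/\mu$ is read off from the momentum equation; this is the representation formula of \cite{ks}. For $\mu=\mu(\te)$, the same computation produces the term $u\te_t$, and hence the heat flux at a single point, which the entropy does not control.

Our main observation is that this flux disappears if $u$ is replaced by a velocity difference $u(x)-u(x-G(x))$, where $G$ vanishes at the point in question but $G_x$ does not. The resulting functional controls the oscillation of $\ln v$ on short intervals, with errors that are quadratic in the first derivatives (Lemma \ref{key}). These errors are bounded by a quantity $\E(t)$ whose time integral is bounded without any pointwise information on $v$ (Lemmas \ref{bony} and \ref{diss}). Here we use an interaction functional of the type introduced by Bony \cite{bo} for discrete Boltzmann models. Once $v$ is bounded, we bound $u$, $\te$ and the $H^1$ norms (Lemmas \ref{low}--\ref{high}). Finally, we divide the time axis into a bounded number of intervals on which $\int\E\,dt$ is small, and alternate the two steps.

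\section{Proof of Theorems \ref{th1} and \ref{th2}}

For power laws, $\te(\mu+\ka)^2/(\mu^3\ka)$ is comparable to $\te^{1-\alpha-\beta}+\te^{1-3\alpha+\beta}$. Also, \eqref{range} gives $\max\{\beta,2\alpha-\beta\}\le1-\alpha<1$. Hence Theorem \ref{th1} is a case of Theorem \ref{th2}, and we assume \eqref{H1}--\eqref{H4} from now on.

Let $(v,u,\te)$ be a strong solution on $[0,T]$. The constants $C,c>0$ have the same dependence as $C_0$; in particular, they do not depend on $T$. We write $a\sim b$ if $ca\le b\le Ca$. A prime on a function denotes its value at a second point $x'$, never a derivative. After rescaling $u$ and $t$ we may take $R=1$, so that
\begin{equation}\label{sys}
v_t=u_x,\qquad u_t=\si_x,\qquad c_v\te_t=q_x+\si u_x,\qquad \si=\frac{\mu u_x-\te}{v},\qquad q=\frac{\ka\te_x}{v}.
\end{equation}
On the half-line we extend $v,\te$ evenly and $u$ oddly, and unlabelled integrals are over $\R$. The extension solves \eqref{sys}, except that in case \eqref{b3} the flux $q$ may jump at $x=0$. Every multiplier that we apply to the temperature equation on $\R$ vanishes at $x=0$ in that case.

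Fix $p<1$ with $p>\max\{1-\alpha,\,1-3\alpha+\beta,\,(1+\alpha)/2\}$, and put $\om=(1+\te)^p$. By \eqref{H2} and \eqref{H3},
\begin{equation}\label{W}
\frac{\te}{\mu^2}+\frac{\te}{\mu\ka}\le\frac{\te(\mu+\ka)^2}{\mu^3\ka}\le C\om.
\end{equation}
Set
\[
\nu=\frac{\te}{\mu v},\qquad
\dd=\frac{\mu u_x^2}{v\te}+\frac{\ka\te_x^2}{v\te^2},\qquad
\ff=\frac{v\si^2}{\mu\te}+\frac{\ka\te_x^2}{v\te^2},\qquad V(t)=\int\dd\,dx.
\]
With $\xi=\mu u_x/\te$, the first terms of $\dd$ and $\ff$ are $\nu\xi^2$ and $\nu(\xi-1)^2$, while $\si/\mu=\nu(\xi-1)$. Therefore
\begin{equation}\label{rel}
\nu\le2(\dd+\ff),\qquad \ff\le2(\nu+\dd),\qquad -\frac\si\mu\ge\frac{\nu-\dd}{2},\qquad(\ln v)_t=\frac\si\mu+\nu.
\end{equation}
The quantities $j=|\si|+|q|/\sqrt\te$ and $n=|u_x|/\sqrt\te+|\te_x|/\te$ satisfy
\begin{equation}\label{jn0}
j^2\le(\mu+\ka)\frac{\te\,\ff}{v},\qquad n^2\le\Big(\frac1\mu+\frac1\ka\Big)v\,\dd.
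\end{equation}
By \eqref{H1} and \eqref{W}, it follows that
\begin{equation}\label{jn}
\frac{j\,n'}{\mu}\le C\sqrt{\om\,\ff\,\dd'}\qquad\text{whenever }\te\sim\te'\text{ and }v\sim v'.
\end{equation}
This remains true if a constant is added to $\si$ in both $j$ and $\ff$.

We start from the entropy estimate. Let $\Sigma(t)=\{x:|\ln\te(x,t)|\ge1\}$.

\begin{lemma}\label{ent}
We have
\begin{equation}\label{en}
\sup_{0\le t\le T}\int\Big(\frac{u^2}{2}+v-\ln v-1+c_v(\te-\ln\te-1)\Big)dx+\int_0^TV\,dt\le C.
\end{equation}
In particular, for every unit interval $I$,
\begin{equation}\label{unit}
\int_Iv\,dx\sim1,\qquad\int_I(\te+u^2)\,dx\le C,\qquad\int_{\Sigma}(1+\te)\,dx\le C.
\end{equation}
Moreover, there are constants $L\ge3$ and $\delta_0>0$ with the following properties.
\begin{enumerate}
\item[(a)] If $J$ is an interval of length $4$ and $\int_J\dd\,dx\le\delta_0$, then $|\ln\te|\le L$ on $J$.
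\item[(b)] If $V(t)\le\delta_0$, then $\Sigma(t)$ is empty.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying the three equations in \eqref{sys} by $1-1/v$, $u$ and $1-1/\te$ gives \eqref{en}, and \eqref{unit} follows. For large $L$, the interval $J$ contains a point where $|\ln\te|\le L-1$. If $|\ln\te|$ exceeds $L$ elsewhere in $J$, then
\[
1\le\int_{J\cap\{L-1\le|\ln\te|\le L\}}\frac{|\te_x|}{\te}\,dx\le C\Big(\int_J\dd\,dx\int_Jv\,dx\Big)^{1/2}.
\]
This proves (a). For (b), argue in the same way on $\{1/2\le|\ln\te|\le1\}$. This set has bounded measure, so the integral of $v$ over it is bounded by \eqref{en}.
\end{proof}

We call a time $t$ \emph{calm} if $V(t)\le\delta_0$. At all other times $1\le CV(t)$, so $\int_\Sigma(1+\te)\,dx\le CV$ at every time.

Our functionals are built from one function of two states. Fix an even $\eta\in C_c^\infty(-1,1)$ with $0\le\eta\le1$ and $\eta=1$ near $0$. Given $g(\te)$, let
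\begin{equation}\label{Phi}
\Phi(\te,\te',w)=g(\te)\,w\,\eta\Big(\frac{w}{\sqrt\te}\Big)\,\eta\Big(\ln\frac{\te'}{\te}\Big).
\end{equation}
Suppose that $|g|+\te|g_\te|+\te^2|g_{\te\te}|\le C\bar g$. Then $\Phi$ is supported in $|\ln(\te'/\te)|\le1$, and
\begin{gather}
|\pa_w^{a}\pa_\te^{b}\pa_{\te'}^{b_1}\Phi|\le C\bar g(\te)\,\te^{(1-a)/2-b-b_1}\qquad(a+b+b_1\le2),\label{sym}\\
|\Phi_w-g(\te)|+\sqrt\te\,(|\Phi_\te|+|\Phi_{\te'}|)\le C\bar g(\te)\min\Big\{1,\frac{|w|}{\sqrt\te}+\Big|\ln\frac{\te'}\te\Big|\Big\}.\label{van}
\end{gather}
In particular, $\Phi_w=g$ and $\Phi_\te=\Phi_{\te'}=0$ when the two states coincide.

The next lemma controls the stress on the hot and cold sets. Put
\[
N(t)=\int_\Sigma\om\ff\,dx,\qquad N_+(t)=\int_{\{\ln\te\ge3\}}\om\ff\,dx.
\]

\begin{lemma}\label{bony}
Let $g$ vanish for $|\ln\te|\le2$ and satisfy the above bounds with $\bar g=\om/\mu$. Then for every $\ve>0$,
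\begin{equation}\label{bo1}
\Big|\int_0^T\!\!\int g(\te)\si\,dxdt\Big|\le C_\ve+\ve\int_0^TN\,dt.
\end{equation}
If also $g=0$ for $\ln\te\le3$, and $\chi(x,t)$ satisfies $|\chi|+|\chi_x|+|\chi_t|\le C$, then
\begin{equation}\label{bo2}
\Big|\int_0^T\!\!\int\chi g(\te)\si\,dxdt\Big|\le C_\ve+\ve\int_0^TN\,dt+C\int_0^TN_+\,dt.
\end{equation}
\end{lemma}

\begin{proof}
Take $\chi=1$ in the first case, and consider
\[
\mathcal B(t)=\iint_{x<x'}\chi(x,t)\,\Phi(\te,\te',u'-u)\,dx\,dx'.
\]
On the support of the integrand, both points lie in $\Sigma$ and $\te\sim\te'$. By \eqref{unit}, when one point is fixed the other ranges over a set of measure at most $C/(1+\te)\le C/\om$. Hence \eqref{W} and \eqref{sym} give
\begin{equation}\label{bo3}
\iint|\Phi|\,dx\,dx'\le C\int_\Sigma\frac{\sqrt\te}{\mu}\,dx\le C\min\{1,V\}.
\end{equation}
Next, by \eqref{sys},
\[
\pa_t\Phi=\Phi_w(\si'_{x'}-\si_x)+c_v^{-1}\Phi_\te(q_x+\si u_x)+c_v^{-1}\Phi_{\te'}(q'_{x'}+\si'u'_{x'}).
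\]
We integrate by parts in $x\in(-\infty,x')$ and in $x'\in(x,\infty)$. On the diagonal, each stress term contributes $-\chi g\si$, and the heat fluxes contribute nothing. By \eqref{sym},
\[
|\si\,\pa_x\Phi_w|+|q\,\pa_x\Phi_\te|+|\Phi_\te\,\si u_x|\le C\om\,\frac{jn}{\mu},
\]
and likewise in $x'$. Integrating out the other variable, we find
\[
\Big|\frac{d\mathcal B}{dt}+2\int\chi g\si\,dx\Big|\le CV+C\int_\Sigma\frac{jn}{\mu}\,dx+C\int_{\{\te\in\operatorname{supp}g\}}|\chi_x|\frac j\mu\,dx.
\]
By \eqref{jn}, the second term on the right is at most $\ve N+C_\ve V$. The last term occurs only in \eqref{bo2}. There $\ka/\mu\le C\om$, because $\beta-\alpha<1-\alpha<p$. Thus \eqref{jn0} and \eqref{rel} give $j/\mu\le C\sqrt{\om\nu\ff}\le C(\om\ff+\dd)$, and the term is at most $C(N_++V)$. Integrate in time and use \eqref{en} and \eqref{bo3}.
\end{proof}

We can now bound the quantity that will measure all errors.

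\begin{lemma}\label{diss}
There is a function $\E(t)\ge V(t)+N(t)$ with $\int_0^T\E\,dt\le C$ and the following property. For every unit interval $I$ and almost every $t$, there is a number $\pi=\pi(I,t)\in[0,C]$, equal to zero unless $t$ is calm, such that
\begin{equation}\label{E1}
\int_I\om\tilde\ff\,dx\le C\E,\qquad\int_I\nu\,dx\le C(1+\E),\qquad\text{where }\ \tilde\ff=\frac{v(\si+\pi)^2}{\mu\te}+\frac{\ka\te_x^2}{v\te^2}.
\end{equation}
At calm times we also have, with $v_I=\int_Iv\,dx$,
\begin{equation}\label{E2}
\int_I\frac{(v-v_I)^2}{v}\,dx\le C\E.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\zeta(\te)\in[0,1]$ be smooth, with $\zeta=0$ for $\ln\te\le2$ and $\zeta=1$ for $\ln\te\ge3$. Define $H$ by $H_\te=\zeta\te^{p-1}$ and $H(1)=0$, so that $0\le\int H\,dx\le C$. Since $\si u_x/\te=v\si^2/(\mu\te)+\si/\mu$, the temperature equation gives
\[
c_v\frac d{dt}\int H\,dx\ge(1-p)\int\zeta\te^p\ff\,dx+\int\zeta\te^p\frac\si\mu\,dx-CV.
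\]
Apply \eqref{bo1} with $g=\zeta\te^p/\mu$. Apply it also with $g=\zeta(1/\te)/\mu$, and use the second and third inequalities in \eqref{rel}. For every $\ve>0$ we obtain
\begin{equation}\label{s1}
\int_0^T\!\!\int_{\{|\ln\te|\ge3\}}\om\ff\,dxdt\le C_\ve+\ve\int_0^TN\,dt.
\end{equation}

\emph{Step 2.} For moderate temperatures we use a virial identity. Fix an even $k\in C_c^\infty(-2,2)$ with $k\ge0$, $\int k=1$ and $k>0$ on $[-1,1]$. Inside double integrals, $k$ stands for $k(x-x')$. Then $\bar v=k*v\sim1$, and $\bar v_x=k_x*v$ and $\bar v_t=k_x*u$ are bounded. The function
\[
Y(x,t)=\int k(x-x')\int_{x'}^x(v(z,t)-1)\,dz\,dx'
\]
satisfies $Y_x=v-\bar v$ and $Y_t=u-k*u$. Also $\|Y\|_{L^2}\le C$, because $v-1$ is bounded in $L^1+L^2$. Hence $|\int uY\,dx|\le C$, and
\begin{equation}\label{vir}
\frac d{dt}\int uY\,dx=\frac12\iint k\,\big[(u-u')^2-(\si-\si')(v-v')\big]dx\,dx'.
\end{equation}
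For $|x-x'|\le2$, let $J$ be the interval of length $4$ centered at $(x+x')/2$. Call the pair \emph{good} if $\int_J\dd\le\delta_0$, and \emph{bad} otherwise. Put $V_*(x)=\int_{x-3}^{x+3}\dd$, so that $V_*(x)\ge\int_J\dd$. By \eqref{unit},
\begin{equation}\label{Vs}
\int(1+v+u^2)V_*\,dx\le CV.
\end{equation}

For a good pair, $\te\sim1$ on $J$, and so $(u-u')^2+(\te-\te')^2\le CV_*(x)$. Let $\Delta=(v-v')^2/(vv')$. If $v\ge v'$, then
\[
(P'-P)(v-v')=\te'\Delta+(\te'-\te)\frac{v-v'}{v}\ge\te'\Delta-|\te-\te'|\sqrt\Delta,
\]
and the case $v\le v'$ is symmetric. Moreover, $|\mu u_x/v|\,|v-v'|\le C\sqrt{\dd\,v'\Delta}$. Therefore
\begin{equation}\label{good}
\iint_{\rm good}k\big[(\si-\si')(v-v')-(u-u')^2\big]\ge c\iint_{\rm good}k\Delta-CV.
\end{equation}

For a bad pair, $1\le CV_*(x)$, so $\iint_{\rm bad}k(u-u')^2\le CV$ by symmetry and \eqref{Vs}. By symmetry again, the stress term equals $2\iint_{\rm bad}k\,\si(v-v')$. Where $\ln\te\le3$, we have $|\si|v\le C(\dd+v+1)$. Where $\ln\te\ge3$, we have
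\[
|\si|v\le\sqrt{\mu\te v\ff}\le\om\ff+Cv\te^{\beta+p},
\]
since $1+\alpha\le2p$. Integrating $\pa_x\te^{(\beta+p)/2}$ from a nearby point where $\te\le C$ gives
\[
\te(x)^{\beta+p}\le C+C\int_{(x-3,x+3)\cap\{\ln\te\ge3\}}\om\ff.
\]
Thus $\iint_{\rm bad}k|\si|v\le C(V+N_+)$.

It remains to consider $-\si v'$. Let $\zeta_1(\te)=\zeta(e^{2-L}\te)$. If $\zeta_1(\te(x))\ne0$, then every pair $(x,x')$ is bad, by Lemma \ref{ent}(a). Where $\zeta_1<1$, \eqref{rel} gives $-\si\ge P/2-C\dd$. Hence
\begin{equation}\label{bad}
-\iint_{\rm bad}k\,\si v'\ge\frac12\iint_{\rm bad}k(1-\zeta_1)Pv'-\int\bar v\,\zeta_1\si\,dx-CV.
\end{equation}
As $p>\alpha$, we may apply \eqref{bo2} with $g=\zeta_1$ and $\chi=\bar v$. Combining this with \eqref{s1}--\eqref{bad}, we see that
\[
S(t)=\iint_{\rm good}k\Delta+\iint_{\rm bad}k(1-\zeta_1)Pv'
\]
satisfies, for every $\ve>0$,
\begin{equation}\label{s2}
\int_0^TS\,dt\le C_\ve+\ve\int_0^TN\,dt.
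\end{equation}

\emph{Step 3.} Suppose $|\ln\te(x)|\le3$. Then $1/v\le C\int k\,(v'/v)\,dx'$, and $v'/v$ is bounded both by $\Delta+2$ and by $C(1-\zeta_1)Pv'$. By \eqref{rel}, every measurable set $E\subset\{|\ln\te|\le3\}$ therefore satisfies
\begin{equation}\label{s3}
\int_E(\nu+\ff)\,dx\le C(S+V+|E|).
\end{equation}
Take $E=\{1\le|\ln\te|\le3\}$, for which $|E|\le CV$. Then \eqref{s1}, \eqref{s2} and \eqref{s3} give $\int_0^TN\,dt\le C_\ve+C\ve\int_0^TN\,dt$. This integral is finite for a strong solution. Choosing $\ve$ small shows that $\E=V+N+S$ has $\int_0^T\E\,dt\le C$.

The bound for $\nu$ in \eqref{E1} follows from \eqref{s3} and \eqref{rel}. If $t$ is not calm, then $1\le C\E$, and \eqref{s3} gives the first bound in \eqref{E1} with $\pi=0$. If $t$ is calm, all pairs are good, and the Cauchy--Schwarz inequality gives
\[
\int_I\frac{(v-v_I)^2}{v}\,dx\le v_I\iint_{I\times I}\Delta\le CS.
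\]
In this case let $\te_I$ be the value of $\te$ at the left end of $I$, and put $\pi=\te_I/v_I$. Then
\[
v(P-\pi)^2\le C\frac{(\te-\te_I)^2}{v}+C\frac{(v-v_I)^2}{v}.
\]
Since $(\te-\te_I)^2\le CV\le C$ on $I$ and $\int_Iv^{-1}dx\le C(1+S)$, we obtain \eqref{E1}.
\end{proof}

The following lemma is the key step, and replaces the representation formula for $v$. For $h>0$, let
\[
O_h(t)=\sup\big\{|\ln v(x_1,t)-\ln v(x_2,t)|:\ x_1,x_2\in\overline\Om,\ |x_1-x_2|\le h\big\}.
\]

\begin{lemma}\label{key}
There are constants $\delta,h_0>0$, with the same dependence as $C$, for which the following holds. Suppose that $0<h\le h_0$, $0\le t_0<t_1\le T$, and
\[
O_h(t_0)\le\frac12,\qquad\int_{t_0}^{t_1}\E\,dt\le\delta.
\]
Then $O_h\le1$ and $|\ln v|\le C/h$ for $t\in[t_0,t_1]$.
\end{lemma}

\begin{proof}
By \eqref{en}, every interval of length $h$ contains a point where $v-\ln v-1\le C/h$. Hence $O_h\le1$ implies
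\begin{equation}\label{hv}
|\ln v|\le C/h,\qquad hv\le C.
\end{equation}
The function $O_h$ is continuous. It is therefore enough to assume $O_h\le1$ on an interval $[t_0,t_2]\subset[t_0,t_1]$ and to prove $O_h\le3/4$ there. The constants below do not depend on $h$.

Fix $x_1,x_2\in\overline\Om$ with $|x_1-x_2|\le h$, and use subscripts $1,2$ for values at these points. Put $x_0=\min\{x_1,x_2\}$ and $I=[x_0,x_0+1]$. Let $\pi$ be as in Lemma \ref{diss}, and put $\tau=\si+\pi$ and $\tilde\jmath=|\tau|+|q|/\sqrt\te$. Note that $u_t=\tau_x$. We never differentiate $\pi$ in time.

\emph{Step 1.} By \eqref{W} and \eqref{unit}, there is a constant $\ell\in(0,1]$ such that $\int\sqrt\te/\mu\,dx\le1/96$ over every interval of length $\ell$. Assume $4h\le\ell$. Choose a smooth $\varphi$ supported in $[x_0+h,x_0+2h]$, with $0\le\varphi\le C/h$ and $\int\varphi=1$. Choose a smooth cutoff $\psi$ with $0\le\psi\le1$, equal to $1$ for $x\le x_0+\ell/2$ and to $0$ for $x\ge x_0+\ell$, with derivatives bounded in terms of $\ell$. For $i=1,2$, define
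\[
G^i(x)=\frac{\psi(x)}2\int_{x_i}^x\Big(1-\int_{x_0}^z\varphi\Big)dz,\qquad x\in I_i=[x_i,x_0+\ell].
\]
For small $h_0$, the function $G=G^i$ satisfies
\begin{gather*}
0\le G\le h,\qquad|G_x|\le\tfrac12,\qquad G(x_i)=0,\qquad G_x(x_i)=\tfrac12,\\
G_{xx}=-\varphi/2\ \text{ on }[x_i,x_0+\ell/2],\qquad|G_{xx}|\le Ch\ \text{ on }[x_0+\ell/2,x_0+\ell].
\end{gather*}
Also $G=G_x=0$ at $x_0+\ell$. Thus $\hat x=x-G(x)$ is a diffeomorphism of $I_i$, with derivative in $[1/2,3/2]$. A hat will denote evaluation at $\hat x$. Since $O_h\le1$, we have $v(z)\sim v(x)$ for $\hat x\le z\le x$.

Take $g=\bar g=1/\mu$ in \eqref{Phi}, and set
\[
Q_i(t)=\int_{I_i}(1-G_x)\,\Phi(\te,\hat\te,u-\hat u)\,dx.
\]
By the choice of $\ell$, we have $|Q_i|\le1/64$. Moreover,
\[
(1-G_x)\hat u_t=\pa_x\hat\tau,\qquad c_v(1-G_x)\hat\te_t=\pa_x\hat q+(1-G_x)\hat\si\,\widehat{u_x}.
\]
We differentiate $Q_i$ and integrate by parts. At both ends of $I_i$ we have $\hat x=x$, so $\Phi_\te=\Phi_{\te'}=0$ there and \emph{no heat flux appears in the boundary terms}. The two stress terms cancel at $x_0+\ell$, and leave $G_x\tau/\mu$ at $x_i$. Thus
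\begin{equation}\label{id}
\frac{dQ_i}{dt}=\frac12\,\frac{\tau_i}{\mu_i}+\int_{I_i}G_{xx}\frac\tau\mu\,dx+\mathcal R_1+\mathcal R_2+\mathcal R_3,
\end{equation}
where
\begin{align*}
\mathcal R_1={}&-\int_{I_i}\Big\{\big[(1-G_x)\tau-\hat\tau\big]\pa_x\Phi_w+c_v^{-1}\big[(1-G_x)q\,\pa_x\Phi_\te+\hat q\,\pa_x\Phi_{\te'}\big]\Big\}dx\\
&+c_v^{-1}\int_{I_i}(1-G_x)\big(\Phi_\te\,\tau u_x+\Phi_{\te'}\hat\tau\,\widehat{u_x}\big)dx,\\
\mathcal R_2={}&\int_{I_i}G_{xx}\Big[\Big(\Phi_w-\frac1\mu\Big)\tau+c_v^{-1}\Phi_\te\,q\Big]dx,\\
\mathcal R_3={}&-c_v^{-1}\pi\int_{I_i}(1-G_x)\big(\Phi_\te\,u_x+\Phi_{\te'}\widehat{u_x}\big)dx.
\end{align*}

\emph{Step 2.} The integrand of $\mathcal R_1$ vanishes unless $|\ln(\hat\te/\te)|\le1$. By \eqref{sym}, it is at most $C\mu^{-1}(\tilde\jmath(x)+\tilde\jmath(\hat x))(n(x)+n(\hat x))$. Hence \eqref{jn} and \eqref{E1} give
\[
|\mathcal R_1|\le C\int_I(\om\tilde\ff+\dd)\,dx\le C\E.
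\]

For $\mathcal R_2$, let $Z(x)=\{z\in[\hat x,x]:|\ln(\te(z)/\te(x))|\le1\}$. Then
\[
\min\Big\{1,\frac{|u-\hat u|}{\sqrt\te}+\Big|\ln\frac{\hat\te}{\te}\Big|\Big\}\le C\int_{Z(x)}n(z)\,dz.
\]
Indeed, this is clear if $Z(x)=[\hat x,x]$, and otherwise $\int_{Z(x)}|\te_x|/\te\ge1$. By \eqref{van}, \eqref{jn} and $|G_{xx}|\le C/h$,
\[
|\mathcal R_2|\le\frac Ch\int_{I_i}\int_{Z(x)}\big(\om\tilde\ff(x)+\dd(z)\big)dz\,dx\le C\E.
\]

The term $\mathcal R_3$ occurs only at calm times. Then $\te\sim1$, so $|u_x|\le C\sqrt{v\dd}$ and
\[
|\Phi_\te|+|\Phi_{\te'}|\le C|u-\hat u|\le C\int_{\hat x}^x\sqrt{v\dd}\,dz.
\]
With \eqref{hv}, this gives $|\mathcal R_3|\le C\sup(hv)\,V\le C\E$.

Now subtract \eqref{id} for $i=2$ from \eqref{id} for $i=1$. The integrals containing $\varphi$ cancel. The remaining part of $\int G_{xx}\tau/\mu$ is at most
\[
Ch\int_I\sqrt{\nu\tilde\ff}\,dx\le C(h^2+\E).
\]
To pass from $\tau$ back to $\si$, note that at calm times
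\[
\pi\,\big|\mu_1^{-1}-\mu_2^{-1}\big|\le C\sqrt{hv_1V}\le C(hv_1+\E).
\]
At such times we claim that $h+hv_1\le C(h\nu_1+\E)$. If $v_1\le2e\,v_I$, this holds because $\nu_1\ge c$. Otherwise $v\ge v_1/e\ge2v_I$ on $[x_0,x_0+h]$, and it follows from \eqref{E2}. At the other times, $\pi=0$ and $h\le C\E$. Using $(\ln v)_t=\si/\mu+\nu$, we conclude that
\begin{equation}\label{ode}
\frac d{dt}\Big(\ln\frac{v_1}{v_2}-2Q_1+2Q_2\Big)\le\nu_1-\nu_2+Ch\nu_1+C\E.
\end{equation}

\emph{Step 3.} The pressure now acts as a restoring force. Suppose that $\ln(v_1/v_2)\ge1/2$. By \eqref{H1}, there is $\delta_1\in(0,1)$ such that $|\ln(\te_2/\te_1)|\le\delta_1$ implies $\te_2/\mu_2\ge e^{-1/4}\te_1/\mu_1$. In that case $\nu_2\ge e^{1/4}\nu_1\ge\frac54\nu_1$.

In the opposite case, integrate $|\te_x|/\te$ over the points between $x_1$ and $x_2$ at which $|\ln(\te/\te_1)|\le\delta_1$. This gives
\[
\delta_1^2\le\frac{Chv_1}{\ka_1\om_1}\int_I\om\tilde\ff\,dx,\qquad\text{and so}\qquad\nu_1\le C\frac{\te_1}{\mu_1\ka_1\om_1}\,\E\le C\E,
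\]
by \eqref{W}. In both cases $\nu_1-\nu_2\le-\nu_1/4+C\E$. For small $h_0$, the right side of \eqref{ode} is therefore at most $C\E$ whenever $\ln(v_1/v_2)\ge1/2$.

If $\ln(v_1/v_2)>1/2$ at a time $t\le t_2$, integrate \eqref{ode} from the last earlier time at which it equals $1/2$. We get
\[
\ln\frac{v_1}{v_2}(t)\le\frac12+\frac8{64}+C\delta\le\frac34
\]
for small $\delta$. Since the ordered pair $(x_1,x_2)$ was arbitrary, the lemma follows.
\end{proof}

In the next three lemmas we assume that
\begin{equation}\label{K}
K^{-1}\le v\le K\qquad\text{on }\Om\times[0,T].
\end{equation}
The constants may then depend on $K$, but still not on $T$. We write $\|\cdot\|$ for the $L^2$ norm in $x$, and fix $s$ with $\alpha<s<1-|\alpha-\beta|$.

\begin{lemma}\label{low}
Under \eqref{K}, we have $\te\ge c$, $|u|\le C$, and
\begin{equation}\label{exp}
\sup_{0\le t\le T}\int_\Sigma\exp\big((c_v\te)^s\big)dx\le C.
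\end{equation}
\end{lemma}

\begin{proof}
First, $\si u_x\ge-\te\nu/4$, and $\nu\le C$ for $\te\le1$ by \eqref{W}. Let
\[
\underline\te(t)=\min\{e^{-1},\inf\te_0\}\exp\Big(-C_1\int_0^tV\Big).
\]
If $\te<\underline\te$ somewhere, then the time is not calm. For large $C_1$ it follows that $c_v(\underline\te-\te)_t\le-q_x$ on $\{\te<\underline\te\}$. Multiplying by $(\underline\te-\te)_+$ gives $\te\ge\underline\te\ge c$. In particular, $\mu\sim\te^\alpha$ and $\ka\sim\te^\beta$ everywhere.

Next we bound $u$ by De Giorgi's method (cf.\ \cite{lsu}). Let $m(t)=\sup_x\te$. Then
\[
m^{\beta+p+1}\le C+C\int_\Sigma\te^{\beta+p-2}\te_x^2\,dx\int_\Sigma\te\,dx\le C(1+\E).
\]
Let $b(t)$ be $0$ at calm times and $m^{2-\alpha}$ at the other times. Then $b$ is bounded in $L^1(0,T)\cap L^r(0,T)$, where $r=(\beta+p+1)/(2-\alpha)>1$. At calm times, $\|u\|_{L^\infty}^2\le2\|u\|\|u_x\|\le C$. Fix $\lambda_0\ge1$ above $\|u_0\|_{L^\infty}$ and above the values of $|u|$ at calm times. For $\lambda\ge\lambda_0$, multiplying the momentum equation by $(u-\lambda)_+$ gives
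\[
U_\lambda:=\sup_t\|(u-\lambda)_+\|^2+\int_0^T\|\pa_x(u-\lambda)_+\|^2dt\le C\int_0^Tb(t)\,|\{u>\lambda\}|\,dt.
\]
In particular, $U_{\lambda_0}\le C$. Put $a=6-4/r>2$. The inequality $\int|w|^a\le C\|w\|^{a/2+1}\|w_x\|^{a/2-1}$, together with those of Chebyshev and H\"older, yields
\[
U_{\lambda+\epsilon}\le C\epsilon^{-a}U_\lambda^{a/2}\qquad(\epsilon>0).
\]
As $a/2>1$, iteration gives $u\le C$. The same argument applies to $-u$.

Finally, $z=c_v\te+u^2$ satisfies $z_t=(q+2u\si)_x-\si u_x$. For large $\Lambda$, take a smooth $B\ge0$ with $B(z)=0$ for $z\le c_v\Lambda/2$ and $B(z)=\exp(z^s)$ for $z\ge c_v\Lambda$. Then
\[
\frac d{dt}\int B(z)\,dx+\int\big[B_{zz}\,z_x(q+2u\si)+B_z\,\si u_x\big]dx=0.
\]
Where $\te\le\Lambda$, the bracket is supported in $\Sigma$ and is bounded by $C_\Lambda(1+\dd)$. Where $\te\ge\Lambda$, put $F=\exp((c_v\te)^s)$. Since $u$ is bounded, we have there $B_z\sim\te^{s-1}F$, $B_{zz}\sim\te^{2s-2}F$, and
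\[
z_x(q+2u\si)\ge c\,\te_x^2-C\te^{|\alpha-\beta|}\mu u_x^2-C\te^2,\qquad\si u_x\ge c\mu u_x^2-C\te^2.
\]
As $s-1+|\alpha-\beta|<0$, for large $\Lambda$ we obtain
\[
\frac d{dt}\int B(z)\,dx+c\int_{\{\te\ge\Lambda\}}\te^{2s-2}F\te_x^2\,dx\le C_\Lambda V+C\int_{\{\te\ge\Lambda\}}\te^{s+1}F\,dx,
\]
with $c,C$ independent of $\Lambda$. By \eqref{unit}, and by integrating $\pa_x(\te^sF)^{1/2}$,
\[
\int_{\{\te\ge\Lambda\}}\te^{s+1}F\,dx\le C\sup_{\{\te\ge\Lambda\}}\te^sF\le C_\Lambda V+C\int_{\{\te\ge\Lambda\}}\te^s\,dx\int_{\{\te\ge\Lambda\}}\te^{2s-2}F\te_x^2\,dx.
\]
Since $\int_{\{\te\ge\Lambda\}}\te^s\,dx\le C\Lambda^{s-1}$, the last term can be absorbed. This proves \eqref{exp}.
\end{proof}

Let $\Theta=2+\sup_{\Om\times[0,T]}\te$. We need a H\"older estimate for $u$ whose dependence on $\Theta$ is explicit. It comes from a maximum principle in three space variables, in the spirit of Kruzhkov's doubling of variables \cite{kr}.

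\begin{lemma}\label{hol}
Under \eqref{K}, there is $\gamma\sim\Theta^{-\alpha}$ such that
\[
|u(x,t)-u(x',t)|\le C\Theta|x-x'|^\gamma\qquad\text{for }|x-x'|\le1,\ 0\le t\le T.
\]
\end{lemma}

\begin{proof}
The coefficient $a=\mu/v$ lies between $a_*=c$ and $a^*=C\Theta^\alpha$. Put $\gamma=a_*/(2a^*)\le1/2$. For $x_1\le x_2\le x_3\le x_1+1$, let $l=x_2-x_1$ and $r=x_3-x_2$, and define
\[
Z=l\int_{x_2}^{x_3}u\,dx-r\int_{x_1}^{x_2}u\,dx,\qquad\Gamma=\Lambda\,lr(l+r)^\gamma.
\]
Write $\pa_i=\pa_{x_i}$. Then $\pa_1^2Z=ru_x(x_1)$, $\pa_2^2Z=-(l+r)u_x(x_2)$ and $\pa_3^2Z=lu_x(x_3)$. Hence
\[
Z_t=r\si(x_1)-(l+r)\si(x_2)+l\si(x_3)\le\sum_{i=1}^3a(x_i)\,\pa_i^2Z+C\Theta(l+r).
\]
On the other hand,
\[
\pa_1^2\Gamma\le2\gamma\Lambda r(l+r)^{\gamma-1},\qquad\pa_3^2\Gamma\le2\gamma\Lambda l(l+r)^{\gamma-1},\qquad\pa_2^2\Gamma=-2\Lambda(l+r)^\gamma,
\]
so that $\sum a(x_i)\pa_i^2\Gamma\le-a_*\Lambda(l+r)^\gamma$.

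Take $\Lambda=C\Theta$ with $C$ large. Then $Z\le\Gamma$ when $lr=0$, when $l+r=1$ (as $|u|\le C$), and at $t=0$ (as $u_0\in H^1$). The function $t\mapsto\sup(Z-\Gamma)_+$ is absolutely continuous, because $u_t\in L^2$. When it is positive, the supremum is attained at an interior point, since $u\to0$ at infinity. For almost every such $t$ we have $u(t)\in H^2$, and at that point $\pa_i^2Z\le\pa_i^2\Gamma$ and hence $Z_t\le0$. Thus the function is nonincreasing, and $Z\le\Gamma$. The same argument applies to $-Z$.

Divide $|Z|\le\Gamma$ by $lr$, and let $l\to0$ or $r\to0$. We find that the mean of $u$ over $[x,x']$ differs from each of $u(x)$ and $u(x')$ by at most $\Lambda|x-x'|^\gamma$.
\end{proof}

We can now bound the temperature from above, together with all the derivatives.

\begin{lemma}\label{high}
Under \eqref{K}, we have $\Theta\le C$ and
\begin{equation}\label{hi}
\sup_{0\le t\le T}\|(v-1,u,\te-1)\|_{H^1}^2+\int_0^T\|(v_x,u_x,\te_x,u_t,\te_t,u_{xx},\te_{xx})\|^2dt\le C.
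\end{equation}
\end{lemma}

\begin{proof}
In this proof, integrals and norms are over $\Om$, and $M$ denotes quantities of the form $C\Theta^C$. Multiplying the momentum equation by $u_t$ and the temperature equation by $\ka\te_t$ gives
\begin{align*}
\frac d{dt}\int\Big(\frac{\mu u_x^2}{2v}-(P-1)u_x\Big)dx+\|u_t\|^2&=\int\Big[\Big(\frac\mu v\Big)_t\frac{u_x^2}{2}-P_tu_x\Big]dx,\\
\frac d{dt}\int\frac{vq^2}{2}\,dx+c_v\int\ka\te_t^2\,dx&=\int\Big(\ka\te_t\,\si u_x-\frac{q^2u_x}{2}\Big)dx.
\end{align*}
Let $X$ be the sum of the two differentiated integrals and of a constant $M$. Since $\|P-1\|\le M$, we can choose this constant so that $X\ge c(1+\|u_x\|^2+\|\te_x\|^2)$. We have
\begin{gather*}
\|q_x\|\le C\|\te_t\|+M(\|u_x^2\|+\|u_x\|),\\
M\int q^2|u_x|\,dx\le M\|q\|^{3/2}\|q_x\|^{1/2}\|u_x\|\le\ve\|q_x\|^2+C_\ve M\|q\|^2X^{2/3}.
\end{gather*}
As $\|u_x\|^2+\|q\|^2\le MV$, it follows that
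\begin{equation}\label{X}
\frac{dX}{dt}+\|u_t\|^2+c\|\te_t\|^2\le M\int u_x^4\,dx+MVX^{2/3}.
\end{equation}

To estimate the quartic term, let $\varsigma=\operatorname{sgn}(\si)\,(|\si|-2\sup P)_+$. Where $\varsigma\ne0$, the function $\mu u_x/v$ has the sign of $\si$ and is comparable to it. Hence
\[
|\varsigma|\le M|u_x|,\qquad|\varsigma_x|\le|u_t|,\qquad u_x^4\le M(u_x^2+\varsigma^3u_x).
\]
For $0<r\le1$, let $u^r(x)$ be the mean of $u$ over $[x-r,x+r]$. It vanishes at $x=0$ in the half-line cases. Lemmas \ref{low} and \ref{hol} give $|u-u^r|\le Mr^\gamma$ and $|u^r_x|\le C/r$. Thus
\[
\int\varsigma^3u_x\,dx=-3\int\varsigma^2\varsigma_x(u-u^r)\,dx+\int\varsigma^3u^r_x\,dx\le M\|u_x^2\|\big(r^\gamma\|u_t\|+r^{-1}\|u_x\|\big),
\]
and therefore
\begin{equation}\label{qu}
\int u_x^4\,dx\le Mr^{2\gamma}\|u_t\|^2+Mr^{-2}\|u_x\|^2.
\end{equation}
Choose $r=\exp(-C\Theta^\alpha\ln\Theta)$ with $C$ large. Then \eqref{X} becomes
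\begin{equation}\label{X2}
\frac{dX}{dt}+\frac12\|u_t\|^2+c\|\te_t\|^2\le Mr^{-2}VX^{2/3}.
\end{equation}
Integrating the resulting inequality for $X^{1/3}$ gives $\sup_t\|\te_x\|^2\le\exp(C\Theta^\alpha\ln\Theta)$.

Suppose that $\Theta\ge7$. At some time, $\te\ge\Theta-4$ on an interval of length $\|\te_x\|^{-2}$, and this interval lies in $\Sigma$. By \eqref{exp},
\[
\big(c_v(\Theta-4)\big)^s\le C\Theta^\alpha\ln\Theta.
\]
Since $s>\alpha$, we conclude that $\Theta\le C$. Now \eqref{qu} and \eqref{X2} give
\[
\sup_t\|(u_x,\te_x)\|^2+\int_0^T\big(\|(u_t,\te_t,q_x)\|^2+\|q\|_{L^\infty}^2\big)dt\le C.
\]

For $v_x$, we differentiate $\mu(\ln v)_t=\si+P$ in $x$ and, as in \cite{wzh}, divide by $\mu$:
\[
(\ln v)_{xt}+\nu(\ln v)_x=\frac1\mu\Big(u_t+\frac{\te_x}{v}-\frac{\mu_\te\te_xu_x}{v}\Big).
\]
The right side is bounded in $L^2(\Om\times(0,T))$, and $\nu\sim1$. Hence
\[
\sup_t\|v_x\|^2+\int_0^T\|(v_x,(\ln v)_{xt})\|^2dt\le C.
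\]
Finally, $u_{xx}=v(\ln v)_{xt}+u_x(\ln v)_x$ and $\te_{xx}=(vq/\ka)_x$. Together with $\|u_x\|_{L^\infty}^2\le2\|u_x\|\|u_{xx}\|$ and \eqref{en}, these identities complete the proof of \eqref{hi}.
\end{proof}

It remains to remove the assumption \eqref{K}.

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\delta$ and $h_0$ be as in Lemma \ref{key}. By Lemma \ref{diss}, there is a partition $0=t_0<\dots<t_m=T$ with $m\le1+C/\delta$ and $\int_{t_i}^{t_{i+1}}\E\,dt\le\delta$. None of the constants $\delta,h_0,C$ depends on pointwise bounds for the solution.

Suppose that $K_i^{-1}\le v\le K_i$ on $[0,t_i]$. For $i=0$ this holds by \eqref{data}. Lemma \ref{high}, applied on $[0,t_i]$, gives $\|(\ln v)_x(t_i)\|\le C(K_i)$; for $i=0$ we use \eqref{data} instead. With
\[
h_i=\min\{h_0,(2C(K_i))^{-2}\},
\]
we have $O_{h_i}(t_i)\le1/2$. Lemma \ref{key} then shows that $K_{i+1}^{-1}\le v\le K_{i+1}$ on $[0,t_{i+1}]$, where $K_{i+1}=\max\{K_i,e^{C/h_i}\}$. Since $m$ is bounded independently of $T$, we obtain \eqref{K} with $K$ independent of $T$.

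Lemmas \ref{low} and \ref{high} now give $\te\sim1$ and \eqref{hi}, uniformly in $T$. By Lemma \ref{loc}, the solution is global and unique, and \eqref{c1} and \eqref{c2} hold. By \eqref{hi}, both $\|(v_x,u_x,\te_x)\|^2$ and its time derivative
\[
2\int_\Om(v_xu_{xx}-u_tu_{xx}-\te_t\te_{xx})\,dx
\]
are integrable on $(0,\infty)$. Hence $\|(v_x,u_x,\te_x)\|\to0$. Interpolation with the uniform $L^2$ bound gives \eqref{c3}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Modify $\mu$ and $\ka$ below $\inf\te$, keeping them smooth and positive, so that they are constant near $\te=0$. In case (ii), modify them also above $\sup\te$, so that they equal $\te^{1/2}$ for large $\te$. The new laws satisfy \eqref{H1}--\eqref{H4}, and the given solution solves the new system on $[0,T^*)$. By uniqueness, it coincides there with the global solution of Theorem \ref{th2}. Lemma \ref{loc} then gives $T^*=\infty$, and \eqref{c1}--\eqref{c3} follow.
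\end{proof}

\end{document}
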